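\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\mc}{\mathcal}
\newcommand{\sD}{{\sf D}}
\newcommand{\sH}{{\sf H}}
\newcommand{\hk}{{\sf p}}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\title{Kasteleyn operators in Yang-Mills backgrounds\\ and the continuum limit of two-dimensional lattice QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lattice QCD is a measure on discrete connections, in which the Yang-Mills weight is multiplied by determinants of discrete Dirac operators. We show that on the two-dimensional torus it has a continuum limit, for every compact connected gauge group, every representation and coupling, any number of flavours and all nonnegative masses. The limit has a density with respect to the Yang-Mills measure, with moments of all orders. It is the same for Wilson fermions and for the square root of the staggered determinant. This proves the validity of ``rooting'' in two dimensions.

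The staggered operator is a Kasteleyn operator twisted by the connection. As in Dub\'edat's analysis of dimers, we view it as a member of a family of discrete Cauchy-Riemann operators, and control its determinant by varying it within the family. Here the potential is non-abelian and is only a distribution, so the variation is carried out separately at each scale and location, in a gauge adapted to both.
\end{abstract}

\tableofcontents

\section{Introduction}

A lattice gauge field assigns an element of a compact group $G$ to each edge of a grid. In the pure Yang-Mills theory its weight is a product over faces. In two dimensions this model can be integrated face by face, and its continuum limit is well understood (\cite{Dri,Lev,Che}). Quarks multiply the weight by the determinant of a discrete Dirac operator. This factor is non-local, it diverges with the cutoff, and it destroys the solvability of the model.

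For an abelian field with non-compact Gaussian action and Wilson fermions, the continuum limit was studied by Weingarten and Challifour (\cite{WC,Wei}); see also \cite{Ito,Sei}. For $G=SU(2)$, Klimek and Kondracki (\cite{KK}) sketched a construction of a continuum measure. More recently, Chandra and Chevyrev (\cite{CC}) obtained uniform moment bounds for a compact abelian field coupled to scalar matter. We know of no proof that the lattice theory with quarks converges when $G$ is non-abelian.

There is a second, related question. The staggered Dirac operator describes several identical quarks, called tastes: two in dimension two, four in dimension four. To simulate a single quark, Marinari, Parisi and Rebbi (\cite{MPR}) proposed to take a root of its determinant, and this is now common practice. The rooted theory is not local at positive mesh (\cite{BGS}), and whether it has the correct limit has been disputed (\cite{Cre}; see \cite{Sharpe} for a review). It is supported by renormalisation group arguments (\cite{Sha}) and by simulations, notably in two dimensions (\cite{DH}). To our knowledge it has not been proved for a fluctuating gauge field, even an abelian one.

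For a fixed smooth abelian field, an answer can be read from work on dimers. In \cite{Dub}, Dub\'edat treats a twisted Kasteleyn matrix as a finite difference version of two Cauchy-Riemann operators at once. He varies the twist, expresses the variation of the determinant through the inverting kernel near the diagonal, and compares this kernel locally with a translation invariant one. On the torus the limit is Quillen's determinant (\cite{Qui}), which is the partition function of a single massless quark. The modulus of the Kasteleyn determinant is, up to a constant, the rooted massless staggered determinant.

We apply this method to a connection sampled from the Yang-Mills measure, and answer both questions in dimension two (Theorems \ref{Thm:det} and \ref{Thm:QCD}). The curvature is now a white noise, so the potential is not a function in any gauge, and it is large enough at the scale of the mesh that it could mix the tastes. The determinant also has to be controlled on rare configurations, since it is to be integrated.

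Section 2 defines the models and summarises the results. Section 3 contains the estimates on the gauge field. In Section 4 we construct the Dirac operator of a rough connection and show that the lattice operators converge to it. The variational analysis is in Section 5, and the continuum limit is taken in Section 6.

\section{Background and overview}

\subsection{Gauge fields}

Fix a closed connected group $G\subset U(d)$, a nonzero $G$-invariant subspace $V\subset\C^d$, and a coupling constant $g>0$. Every finite-dimensional unitary representation of a compact connected Lie group is of this form. Matrices carry the Hilbert-Schmidt norm $|\cdot|$. Constants $c,C$ may depend on $G,V,g$, and never on the mesh.

Let $\T=\R^2/\Z^2$ and let $\Lambda_j\subset\T$ be the square grid of mesh $2^{-j}$. Its faces are the {\em squares of level $j$}. Throughout,
$$N=2^n,\qquad a=1/N,\qquad n\geq 5.$$
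A {\em connection} on $\Lambda_n$ is a family $U_{xy}=U_{yx}^{-1}\in G$ indexed by oriented edges. We write $U_\gamma$ for the product along a path $\gamma$, and $\one$ for the trivial connection. A gauge transformation $h$ replaces $U_{xy}$ with $h(x)U_{xy}h(y)^{-1}$. For $j\leq n$, products along the edges of $\Lambda_j$ define a connection $U^{(j)}$ on $\Lambda_j$.

The lattice Yang-Mills measure is
$$\P_N(dU)\propto\prod_{{\rm faces}\ f}w_N(U_{\partial f})\prod_{{\rm edges}\ e}dU_e .$$
Here $w_N$ is a probability density on $G$, for which we allow two choices:
$$w_N(u)\propto\exp\left(-\frac{N^2}{2g^2}|u-1|^2\right)\quad\textrm{(Wilson action)},\qquad w_N=\hk_{g^2/N^2}\quad\textrm{(Villain action)},$$
where $\hk_t$ is the kernel of $e^{t\Delta/2}$ on $G$. Integrating out an edge between two distinct faces merges them and convolves their weights. So $U^{(j)}$ has a law of the same form, with weight $w_N^{*4^{n-j}}$.

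In particular the Villain measures are consistent. Their projective limit $\P$ is the {\em Yang-Mills measure}. It is carried by the compact space of consistent sequences $U=(U^{(j)})_{j\geq 0}$, which we call continuous connections. Convergence $U_N\rightarrow U$ means that $U_N^{(j)}\rightarrow U^{(j)}$ for every $j$.

\subsection{Lattice fermions}

Fermion fields are periodic in the first coordinate and antiperiodic in the second. For $\mu=1,2$, set $U_\mu(x)=U_{x,x+ae_\mu}$, $(\tau_\mu\psi)(x)=\psi(x+ae_\mu)$ and $T_\mu=U_\mu\tau_\mu$. Define
$$\nabla_\mu=\frac{T_\mu-T_\mu^*}{2a},\qquad W=\sum_\mu\frac{2-T_\mu-T_\mu^*}{2a},\qquad D_U=\sigma_1\nabla_1+\sigma_2\nabla_2+rW .$$
The $\sigma_i$ are the Pauli matrices, $D_U$ acts on $\C^2\otimes V$-valued functions, and $r\in\{0,1\}$. For $r=1$ this is the {\em Wilson operator}. The {\em staggered operator} acts on $V$-valued functions by
$$D_U^{st}=\nabla_1+(-1)^{x_1/a}\nabla_2 .$$
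For $r=0$, conjugation by $\sigma_1^{x_1/a}\sigma_2^{x_2/a}$ turns $D_U$ into $D_U^{st}\oplus D_U^{st}$ (\cite{KS}). This lets us treat both operators together. We set
$$\nu=1\ \textrm{ if }r=1,\qquad\nu=4\ \textrm{ if }r=0 .$$

A {\em mass} is a continuous function $m$ on $\T$. We have $D_U+D_U^*\geq 0$ and $D_U^*=\sigma_3D_U\sigma_3$. Hence $\det(D_U+m)$ does not vanish when $\Re m>0$, and it is nonnegative when $m\geq 0$. If $m\geq 0$, an element of $\ker(D_U+m)$ is annihilated by $m$, hence by $D_U$. By antiperiodicity, $D_\one+m$ is then invertible. The weight of one flavour is
\begin{equation}\label{eq:weight}
{\mc D}_N(U,m)=\left(\frac{\det(D_U+m)}{\det(D_\one+m)}\right)^{1/\nu}.
\end{equation}
We take the nonnegative root for $m\geq 0$, and continue it analytically to $\Re m>0$. For $r=0$, \eqref{eq:weight} is the square root of $\det(D^{st}_U+m)/\det(D^{st}_\one+m)$.

\subsection{Kasteleyn operators and their families}

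Order the vertices by colour. Then
$$2aD^{st}_U=\begin{pmatrix}0&K_U\\-K_U^*&0\end{pmatrix},$$
where $K_U$ is the Kasteleyn matrix of the square grid, with each entry multiplied by the corresponding parallel transport. So for $r=0$ we have ${\mc D}_N(U,0)=|\det K_U/\det K_\one|$. For a fixed abelian potential of class $C^1$, such ratios are analysed in Section 5 of \cite{Dub}. The holomorphic and antiholomorphic parts of the inverting kernel there are the two tastes.

We shall work with the self-adjoint family
$$H_{U,m}=\begin{pmatrix}0&(D_U+m)^*\\ D_U+m&0\end{pmatrix},\qquad\log|\det(D_U+m)|=\frac12\Tr\log|H_{U,m}| .$$
We always assume $N\geq\|m\|_\infty$, so that $\|H_{U,m}\|\leq 7N$.

\subsection{Main results}

The following statements hold for both actions and for $r=0,1$. None of the limits depends on these choices.
\begin{itemize}
\item {\em Operators} (Proposition \ref{Prop:spec}). Almost every connection under $\P$ has a skew-adjoint Dirac operator $\sD_U$ with discrete spectrum. The lattice operators converge in norm resolvent sense to $\nu$ copies of it. In particular the two staggered tastes decouple and become identical.
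\item {\em Determinants} (Theorem \ref{Thm:det}). There are constants $c_N$, independent of the mass, such that $(U,c_N{\mc D}_N(U,m))$ converges in law to $(U,{\mc D}(U,m))$ for every $m\geq 0$. The limit is a renormalised determinant of $\sD_U+m$. All moments converge.
\item {\em Correlators} (Theorem \ref{Thm:QCD}). For masses $m_1,\dots,m_F\geq 0$, the probability measure proportional to $\prod_i{\mc D}_N(U,m_i)\P_N(dU)$ converges to the one proportional to $\prod_i{\mc D}(U,m_i)\P(dU)$. For positive masses, the joint correlators of Wilson loops and scalar densities $\bar\psi\psi$ also converge, once the free contribution is removed.
\end{itemize}
The volume is finite, although arbitrary, since changing it amounts to changing $g$ and the masses. The mesh goes to zero along powers of two. We make no claim about infinite volume, negative masses, or higher dimensions.

The argument for the determinant runs as follows. We write $\log{\mc D}_N$ as a sum, over dyadic squares, of local gauge invariant terms. On a square of side $1/k$ the connection is typically within $O(1/k)$ of the trivial one. The first variation cancels, so the local term is $O(k^{-2})$. The $k^2$ terms of one scale are essentially independent. Their sum thus has a mean of order one, which is absorbed in $c_N$, and a fluctuation of order $1/k$, which is summable over dyadic $k$. Finally, each local term is bounded from above for {\em every} connection. This takes care of large fields.

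\section{Estimates on the gauge field}

\subsection{Holonomies}

The second statement below goes back to \cite{BS,Dri}.

\begin{Lem}\label{Lem:conv}
\begin{enumerate}
\item If $\ell\leq N^2$ and $u$ has density $w_N^{*\ell}$, then $P(|u-1|>t)\leq Ce^{-ct^2N^2/\ell}$.
\item For fixed $j$, $w_N^{*4^{n-j}}\rightarrow\hk_{g^24^{-j}}$ uniformly. Consequently $U$ converges in law under $\P_N$, with limit $\P$.
\end{enumerate}
\end{Lem}
\begin{proof}
1. For $\ell=1$ this is the Gaussian tail of $w_N$. Let $u_1,\dots,u_\ell$ be independent with density $w_N$. Since $u_b$ and $u_b^{-1}$ have the same law, $Eu_b-1=-\frac12E(u_b-1)^*(u_b-1)=O(N^{-2})$. So
$$u_1\cdots u_\ell-1=\sum_bu_1\cdots u_{b-1}(u_b-1)$$
is a martingale with sub-Gaussian increments of size $1/N$, plus a drift of order $\ell/N^2\leq\sqrt\ell/N$.

2. Only the Wilson action needs an argument. Let $\pi$ be an irreducible representation with dimension $d_\pi$, character $\chi_\pi$ and Casimir eigenvalue $c_\pi$. Set $\hat w(\pi)=d_\pi^{-1}\int\chi_\pi w_N$, so that $w_N^{*\ell}=\sum d_\pi\hat w(\pi)^\ell\chi_\pi$. As $w_N$ is positive definite, $\hat w(\pi)\geq 0$. For fixed $\pi$, Laplace's method gives $\hat w(\pi)=1-g^2c_\pi/(2N^2)+o(N^{-2})$.

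Let $X$ be a unit vector of the Lie algebra. The eigenvalues $iy$ of $d\pi(X)$ satisfy $y^2\leq c_\pi$, and the average of $y^2$ over eigenvalues and over $X$ is $c_\pi/\dim G$. We have $w_N\geq cN^{\dim G}$ on the ball of radius $1/N$. The radial average of $1-\cos(\rho y)$ over this ball is at least $c\min(y^2/N^2,1)\geq cy^2\min(N^{-2},c_\pi^{-1})$. Therefore
$$1-\hat w(\pi)\geq c\min(c_\pi/N^2,1).$$
For $\ell=4^{n-j}$, the terms with $c_\pi\leq N^2$ are dominated by the summable $d_\pi^2e^{-c4^{-j}c_\pi}$. The others add up to at most $(1-c)^{\ell-2}\|w_N\|_2^2$, which goes to zero.
\end{proof}

Fix once and for all
$$\alpha=7/8,\qquad s=1/5,\qquad\gamma=\alpha+s-1>0.$$
Let $q$ be a square of level $j\geq 4$. We always write $k=2^j$, and denote by $B_q$ the closed concentric square of side $3/k$. A {\em dyadic rectangle} is a product of two dyadic intervals. Set
$$[U]_q=\max_{R\subset B_q}\frac{|U_{\partial R}-1|}{(k^2|R|)^{\alpha/2}},\qquad[U]=\sup_R\frac{|U_{\partial R}-1|}{|R|^{\alpha/2}} .$$
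Here $R$ is a dyadic rectangle on the grid carrying $U$, and $|R|$ is its area. Its sides are at most $1/k$ in the first expression and at most $1/16$ in the second. Thus $[U]_q\leq k^{-\alpha}[U]$. Let $\P^q$ be the probability measure on connections on $B_q$ with density $\prod_{f\subset B_q}w_N(U_{\partial f})$.

\begin{Lem}\label{Lem:indep}
\begin{enumerate}
\item $\E^q\exp(ck^2[U]_q^2)\leq C$.
\item The squares of level $j$ can be split into $32$ classes such that, within each class, the joint law under $\P_N$ of the restrictions $U_{|B_q}$ is at most $C\bigotimes_q\P^q$.
\end{enumerate}
In particular $[U]$ is tight under $\P_N$, and finite $\P$-almost surely.
\end{Lem}
\begin{proof}
1. Under $\P^q$, $U_{\partial R}$ has density $w_N^{*N^2|R|}$. There are $9\cdot2^{i+l}$ rectangles with sides $2^{-i}/k$ and $2^{-l}/k$. For $tk\geq 1$, Lemma \ref{Lem:conv} gives
$$\P^q([U]_q>t)\leq C\sum_{i,l\geq 0}2^{i+l}\exp\left(-ct^2k^22^{(1-\alpha)(i+l)}\right)\leq Ce^{-c't^2k^2}.$$

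2. Each $B_q$ avoids one of the squares $[0,\frac14]^2$, $[\frac12,\frac34]^2$; call it $\Omega$. Classify $q$ by $\Omega$ and by its position modulo $4/k$. The blocks $B_q$ of one class are disjoint and have connected complement. Integrating out the edges inside $\Omega$ leaves the factor $w_N^{*N^2/16}(U_{\partial\Omega})$, which we bound by $C$. Choose a dual spanning tree, rooted at $\Omega$, of the faces outside the blocks. Integrate out the edges that it crosses, starting from the root. Each integration removes one face weight, and the weights of the blocks remain. The normalising constant of $\P_N$ is $\iint w_N^{*N^2}(uvu^{-1}v^{-1})dudv\geq c$.

The last assertion follows by taking $j=4$.
\end{proof}

\subsection{A local gauge}

A {\em dyadic segment} is a horizontal or vertical segment of $\Lambda_n$, on any line of the grid, whose projection on its own direction is a dyadic interval. The next lemma is a local version of Chevyrev's dyadic gauge fixing (\cite{Che}), where norms involving thin rectangles also appear.

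\begin{Lem}\label{Lem:gauge}
There is $\eps_0>0$ with the following property. If $\eps=[U]_q\leq\eps_0$, there is a gauge transformation $h_q$ on $B_q$ after which
\begin{equation}\label{eq:gauge}
|U_I-1|\leq C\eps(k|I|)^\alpha,\qquad|U_I-U_{I'}|\leq C\eps(k\delta)^{\alpha/2}.
\end{equation}
Here $I,I'\subset B_q$ are dyadic segments of length at most $1/k$ which differ by a transverse translation of size $\delta$. The restriction of $h_q$ to $\Lambda_i$, $i\geq j$, is a continuous function of $U^{(i)}$ that does not depend on $n$.
\end{Lem}
\begin{proof}
Trivialise $U^{(j)}$ on a fixed spanning tree of $\Lambda_j\cap B_q$. Let $\rho_i$ be the maximum of $|\log U_e|$ over the edges of $\Lambda_i\cap B_q$, so that $\rho_j\leq C\eps$. To pass from level $i$ to level $i+1$, choose the gauge at the midpoint of each edge $e$ so that both halves carry $\exp(\frac12\log U_e)$. Then do the same for the horizontal median of each square.

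Let $X_b,X_t,X_l,X_r$ be the logarithms on the bottom, top, left and right sides of a square, oriented rightwards or upwards. We compute modulo $O(\rho_i^2+\eps(k2^{-i})^\alpha)$. The holonomy around the square gives $X_t-X_b=X_r-X_l$. The holonomy around its lower half shows that the median carries $X_b+\frac12(X_r-X_l)=\frac12(X_b+X_t)$. The holonomies around the two left quarters then show that each inner vertical edge carries $\frac14(X_l+X_r)$. Hence
$$\rho_{i+1}\leq\tfrac12\rho_i+C\rho_i^2+C\eps(k2^{-i})^\alpha .$$
Since $2^{-\alpha}>\frac12$, induction gives $\rho_i\leq C\eps(k2^{-i})^\alpha$ when $\eps_0$ is small.

Now let $|I|=2^{-i}$, and suppose that $I,I'$ lie on consecutive lines of $\Lambda_l$, $l\geq i$. They bound a dyadic rectangle whose other sides are edges of $\Lambda_l$. So $|U_I-U_{I'}|\leq C\eps(k^22^{-i-l})^{\alpha/2}$. Summing along the binary expansion of the transverse coordinate gives the first bound in \eqref{eq:gauge}, and the second one for $\delta\leq|I|$. For $\delta>|I|$, the second bound follows from the first.
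\end{proof}

\section{Dirac operators in a rough connection}

This section is deterministic. Masses may take any complex values.

\subsection{Inverting kernels in a small field}\label{ss:small}

\paragraph{Set-up.} Let $q$ be a square of level $j$, $4\leq j<n$. Assume
\begin{equation}\label{eq:small}
\eps=[U]_q\leq\eps_0,\qquad\|m\|_\infty\leq\eps_0k .
\end{equation}
On $B_q$, apply the gauge transformation $h_q$, and unfold the antiperiodic boundary condition. Then embed $B_q$ in a periodic grid of side $4/k$, with $U=1$ and $m=0$ outside $B_q$. We call this grid the {\em small torus}. In this subsection all operators act on it, and sums over vertices with weight $a^2$ are written as integrals. Set
$$L_0=H_{\one,0}/k,\qquad Q=(H_{U,0}-H_{\one,0})/k,\qquad M=(H_{\one,m}-H_{\one,0})/k,$$
so that $H_{U,m}/k=L_0+Q+M$. Set also $\omega=(1+L_0^2)^{1/2}$ and $\|u\|_t=\|\omega^tu\|$.

The operator $a^2H_{\one,0}^2$ is the scalar Fourier multiplier
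$$\sum_\mu\sin^2a\xi_\mu+r^2\Big(\sum_\mu(1-\cos a\xi_\mu)\Big)^2 .$$
It has $\nu$ zeroes, all non-degenerate. It follows that $\omega\leq C/(ka)$ and
\begin{equation}\label{eq:trace}
\Tr\omega^{-t}\leq C_t\qquad(t>2).
\end{equation}
Moreover, for $0\leq t\leq 1$,
\begin{equation}\label{eq:transl}
\|u(\cdot+\delta e_\mu)-u\|\leq C(k|\delta|)^t\|u\|_t .
\end{equation}
This holds for $\delta\in a\Z$ when $r=1$, but only for $\delta\in 2a\Z$ when $r=0$.

Let $A_\mu=(U_\mu-1)/a$. For $j\leq i\leq n$, let $A_\mu^{[i]}$ be its average over dyadic segments of length $2^{-i}$ in the direction $\mu$.

\begin{Lem}\label{Lem:form}
If $\eps_0$ is small enough, the following holds under \eqref{eq:small}.
\begin{enumerate}
\item $|A_\mu^{[i]}|\leq C\eps k(k2^{-i})^{\alpha-1}$, and
\begin{equation}\label{eq:form}
\langle u,(D_U-D_\one)v\rangle=\frac12\sum_\mu\left\langle u,\sigma_\mu\big(A_\mu^{[i]}\tau_\mu+\tau_\mu^*A_\mu^{[i]}\big)v\right\rangle+O\left(\eps k(k2^{-i})^\gamma\|u\|_s\|v\|_s\right).
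\end{equation}
In particular $\|\omega^{-s}Q\omega^{-s}\|\leq C\eps$.
\item Let $L=L_0+tQ+t'M$ with $t,t'\in[0,1]$, and $S_z=(z-L)^{-1}$. If $z$ is at distance at least $1$ from the spectrum of $L$, then $\|\omega^{1/2}S_z\omega^{1/2}\|\leq C(1+|z|^2)$.
\end{enumerate}
\end{Lem}
\begin{proof}
1. If $I',I''$ are the halves of $I$, then $U_I-1=(U_{I'}-1)+(U_{I''}-1)+(U_{I'}-1)(U_{I''}-1)$. Iterate this down to the mesh. As $2\alpha>1$, \eqref{eq:gauge} gives
\begin{equation}\label{eq:sewing}
\Big|\sum_{e\subset I}(U_e-1)-(U_I-1)\Big|\leq C\eps^2(k|I|)^{2\alpha}.
\end{equation}
The bound on $A_\mu^{[i]}$ follows.

We drop the index $\mu$. By unitarity,
\begin{equation}\label{eq:skew}
A+A^*=-aA^*A=O\left(\eps^2k(ka)^{2\alpha-1}\right).
\end{equation}
Up to operators of this size, replacing $\one$ by $U$ adds $\frac12(A\tau+\tau^*A)$ to $\nabla$, and adds terms $-\frac12(A\tau-\tau^*A)$ to $W$. Taking components, we have to estimate $\int Aw^\pm$, where
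$$w^\pm=\bar u\,\tau v\pm\overline{\tau u}\,v .$$
The term $w^-$ occurs only for $r=1$. In that case $\|w^-\|_{L^1}\leq C(ka)^s\|u\|_s\|v\|_s$ by \eqref{eq:transl}. Since $A=A^{[n]}$, this term is part of the error in \eqref{eq:form}.

For $w^+$ we claim that, for {\em all} $\delta\in a\Z$ and both values of $r$,
\begin{equation}\label{eq:current}
\|w^+(\cdot+\delta e_\mu)-w^+\|_{L^1}\leq C(k|\delta|)^s\|u\|_s\|v\|_s .
\end{equation}
For $\delta\in2a\Z$ this follows from \eqref{eq:transl}. For a single step it follows from the identity
$$w^+-\tau^*w^+=\bar u\,(\tau v-\tau^*v)+\overline{(\tau u-\tau^*u)}\,v,$$
which involves only double steps. Denote averages of $w^+$ in the same way as those of $A$. Then
$$\int(A-A^{[i]})w^+=\sum_{l=i}^{n-1}\int A^{[l+1]}\left(w^+-(w^+)^{[l]}\right).$$
By \eqref{eq:current}, the term of index $l$ is $O(\eps k(k2^{-l})^\gamma\|u\|_s\|v\|_s)$. This proves \eqref{eq:form}. Taking $i=j$ gives the bound on $Q$.

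2. The operator $\omega^{-1/2}(i-L_0)\omega^{-1/2}$ is unitary, and $\|\omega^{-1/2}(tQ+t'M)\omega^{-1/2}\|\leq C\eps_0\leq\frac12$. This settles the case $z=i$. In general, write $S_z=S_i+(i-z)S_i^2+(i-z)^2S_iS_zS_i$.
\end{proof}

\subsection{The continuous operator}\label{ss:cont}

Consider connections $U_N$ along a sequence $N\rightarrow\infty$, such that
\begin{equation}\label{eq:seq}
U_N\rightarrow U,\qquad\sup_N[U_N]\leq K<\infty .
\end{equation}
Fix $j$ so large that \eqref{eq:small} holds for all squares $q$ of level $j$ and all $N$. The interiors of the blocks $B_q$ will serve as charts.

\paragraph{Bundle.} On $B_q\cap B_{q'}$, the two gauges differ by $\Theta_{qq'}=\pm h_qh_{q'}^{-1}$, where the constant sign comes from antiperiodicity. The increment of $\Theta_{qq'}$ along a dyadic segment $I$ is at most the sum of the values of $|U_I-1|$ in the two gauges. So these functions are uniformly $\alpha$-H\"older. They converge at dyadic points by Lemma \ref{Lem:gauge}, hence uniformly.

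The limits define a continuous Hermitian bundle with fibre $\C^2\otimes V$. Let ${\mc H}$ be its space of $L^2$ sections $\psi=(\psi_q)$. We identify ${\mc H}$ with $L^2(\T,\C^2\otimes V)$ by using $\psi_q$ on $q$.

\paragraph{Potential.} In each chart and for fixed $i$, the function $A_\mu^{[i]}$ converges uniformly as $N\rightarrow\infty$. Indeed, by \eqref{eq:sewing}, $\sum_{e\subset I}(U_e-1)$ is within $O(2^{(1-2\alpha)l})$ of $\sum(U_{I'}-1)$, where $I'$ runs over the dyadic subsegments of $I$ of length $2^{-l}$. Each $U_{I'}$ converges when its transverse coordinate is dyadic, and is equicontinuous in that coordinate by \eqref{eq:gauge}. This is the step which excludes oscillations from one line of the grid to the next. Such oscillations would couple the tastes.

The limit ${\mc A}_\mu^{[i]}$ is skew-Hermitian by \eqref{eq:skew}. The telescoping sum in the proof of Lemma \ref{Lem:form} shows that
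$${\mc A}_q(u,v)=\lim_{i\rightarrow\infty}\sum_\mu\int u^*\sigma_\mu{\mc A}_\mu^{[i]}v$$
exists and is continuous for $u,v$ in the Sobolev space $W^{s,2}$, supported in a compact subset of the chart. This form is skew-Hermitian. It is also local, so that it is enough for $u$ to have compact support.

\paragraph{Operator.} For $\psi,f\in{\mc H}$, we say that $\sD_U\psi=f$ if in every chart $\psi_q\in W^{1/2,2}_{loc}$ and
\begin{equation}\label{eq:weak}
\sum_\mu\langle u,\sigma_\mu\partial_\mu\psi_q\rangle+{\mc A}_q(u,\psi_q)=\langle u,f_q\rangle
\end{equation}
for all smooth compactly supported $u$. By density, \eqref{eq:weak} extends to compactly supported $u\in W^{1/2,2}$.

Take a smooth partition of unity $\sum\chi_q^2=1$ subordinate to the charts, and $u=\chi_q^2\psi_q$. Real parts give
$$\Re\langle\chi_q^2\psi,f\rangle=-\frac12\sum_\mu\int\partial_\mu(\chi_q^2)\,\psi^*\sigma_\mu\psi .$$
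The function $\psi^*\sigma_\mu\psi$ does not depend on the chart, so the sum over $q$ vanishes. Thus $\sD_U$ is skew-symmetric, and
$$\sH_{U,m}=\begin{pmatrix}0&-\sD_U+\bar m\\ \sD_U+m&0\end{pmatrix}$$
is symmetric.

\subsection{Convergence}

We embed lattice fields isometrically in ${\mc H}^\nu$ by a map ${\mc J}_N$. First put the field in the gauge $h_q$ on each (half-open) square $q$. If $r=1$, extend it to a piecewise constant function. If $r=0$, the four unitary operators
$$\Sigma^\kappa=\big((-1)^{x_1/a}\sigma_2\big)^{\kappa_1}\big((-1)^{x_2/a}\sigma_1\big)^{\kappa_2},\qquad\kappa\in\{0,1\}^2,$$
commute with $D_U$, with $\omega$ and with gauge transformations. The components of ${\mc J}_N\psi$ are then the averages of the $\Sigma^\kappa\psi$ over cells of $2\times2$ vertices. In both cases ${\mc J}_N{\mc J}_N^*\rightarrow1$ strongly. We use the same notation for pairs of fields.

\begin{Prop}\label{Prop:spec}
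Assume \eqref{eq:seq} and write $H_N=H_{U_N,m}$. Then $\sH_{U,m}$ is self-adjoint with compact resolvent, and
$${\mc J}_N(i-H_N)^{-1}{\mc J}_N^*\longrightarrow\left((i-\sH_{U,m})^{-1}\right)^{\oplus\nu}$$
in operator norm. In particular, the ordered eigenvalues of $|H_N|$ converge to those of $|\sH_{U,m}|$, each repeated $\nu$ times. Moreover
\begin{equation}\label{eq:weyl}
\Tr(1+H_N^2)^{-3}\leq C(K,\|m\|_\infty).
\end{equation}
\end{Prop}
\begin{proof}
Let $\chi$ be smooth with compact support in a chart. We may regard $\chi\psi$ as a field on the small torus. Since $\|[H_N,\chi]\|\leq C\|\nabla\chi\|_\infty$, Lemma \ref{Lem:form} gives
\begin{equation}\label{eq:elliptic}
\|\chi\psi\|_{1/2}\leq C_{\chi,k}\|(i-H_N)\psi\| .
\end{equation}
So $\chi(i-H_N)^{-1}$ is $\omega^{-1/2}$ times a bounded operator. By \eqref{eq:trace} its Schatten norm of order $6$ is bounded. Summing over a partition of unity gives \eqref{eq:weyl}.

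Let $f_N\rightarrow f$ weakly, and set $\psi_N=(i-H_N)^{-1}{\mc J}_N^*f_N$. By \eqref{eq:elliptic}, \eqref{eq:transl} and the Riesz-Kolmogorov criterion, ${\mc J}_N\psi_N$ is relatively compact. Let $\psi$ be a limit point. As the transition functions converge uniformly, convergence holds throughout each chart. By Fatou's lemma on the Fourier side, the components of $\psi$ satisfy the bound \eqref{eq:elliptic} in $W^{1/2,2}$.

We claim that $(i-\sH_{U,m})\psi^\kappa=f^\kappa$ for each component. Replacing $\psi_N$ by $\Sigma^\kappa\psi_N$, we may assume $\kappa=0$. In a chart, $\psi^0$ is simply the weak limit of $\psi_N$. Let $u$ be a test function, let $\chi=1$ near its support, and let $v_N$ be one of the two fields making up $\chi\psi_N$, with weak limit $v$. Summation by parts gives
$$\langle u,D_\one v_N\rangle\rightarrow\sum_\mu\langle u,\sigma_\mu\partial_\mu v\rangle .$$
For fixed $i$, the main term in \eqref{eq:form} converges to $\sum_\mu\int u^*\sigma_\mu{\mc A}_\mu^{[i]}v$, because $A_\mu^{[i]}$ converges uniformly. The error is $O(2^{-\gamma i})$, uniformly in $N$, by \eqref{eq:elliptic}. Hence $\langle u,D_{U_N}v_N\rangle$ converges to the left-hand side of \eqref{eq:weak}, evaluated at $v$. The same holds with the opposite sign for $D^*_{U_N}=\sigma_3D_{U_N}\sigma_3$. The claim follows.

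So $i-\sH_{U,m}$ is onto, and likewise $-i-\sH_{U,m}$. Being symmetric, $\sH_{U,m}$ is self-adjoint. Its resolvent is compact by the $W^{1/2,2}$ bound. The limit point $\psi$ is therefore unique. Thus the difference of the two operators in the statement maps every weakly convergent sequence to one that converges strongly to zero, and the same is true along subsequences. This is convergence in norm. Singular values then converge.
\end{proof}

If $[U]<\infty$, the proposition applies to $U_N=U^{(n)}$. So the spectrum of $\sH_{U,m}$ does not depend on the choice of $j$, and is a measurable function of $U$. For $U=\one$ we recover the flat antiperiodic Dirac operator, which is invertible.

\section{Variational analysis}

\subsection{Scale decomposition}

We use a logarithmic variant of Bauerschmidt's finite range decomposition (\cite{Bau}). Fix an even function $\varphi\geq0$ on $\R$, with $\varphi(0)=1$, whose Fourier transform $\hat\varphi$ is smooth and supported in $[-1,1]$. It extends to an entire function, which decays faster than any power in horizontal strips. Set $\Phi(x)=\int_{|x|}^\infty\varphi(y)dy/y$. For $\lambda=8N\sin\theta$, $|\Re\theta|\leq\pi/2$, define
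$$P_t(\lambda)=\sum_{l\in\Z}\varphi(t(\theta-\pi l)),\qquad\phi_j=\int_{N/2k}^{N/k}P_t\frac{dt}t,\qquad\Phi_{N,J}=\int_{N2^{-J}}^\infty P_t\frac{dt}t .$$

\begin{Lem}\label{Lem:decomp}
Let $J\leq j<n$.
\begin{enumerate}
\item On $[-7N,7N]$ we have $-\log|\lambda|=C_N+\Phi_{N,J}(\lambda)+\sum_{i=J}^{n-1}\phi_i(\lambda)$ for a constant $C_N$.
\item $\phi_j$ is an even real polynomial of degree at most $N/k$, nonnegative on $[-7N,7N]$. If $z$ is within distance $1$ of $[-7N/k,7N/k]$, then $|\phi_j(kz)|\leq C(1+|z|)^{-10}$.
\item $\Phi_{N,J}\geq0$, and $\Phi_{N,J}(\lambda)\leq C_{J,\delta}|\lambda|^{-10}$ for $\delta\leq|\lambda|\leq7N$. If $\lambda_N\rightarrow\lambda$, then $\Phi_{N,J}(\lambda_N)\rightarrow\Phi(2^{-J-3}\lambda)$ in $[0,\infty]$.
\end{enumerate}
\end{Lem}
\begin{proof}
Poisson summation gives $P_t=(\pi t)^{-1}\sum_{y\in\Z}\hat\varphi(2y/t)\cos2y\theta$. This is an even polynomial in $\lambda$ of degree at most $t$. Since $\int_0^1\hat\varphi=\pi$, the Fourier coefficient of index $y\neq0$ of $\int_1^\infty P_tdt/t$ is $1/(2|y|)$. This is also that of $-\log|\sin\theta|$, which proves 1.

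In 2. we have $|kz|\leq\frac{15}{16}\cdot8N$. So $|\Im\theta|\leq Ck/N$, $|\theta|\geq ck|z|/N$, and $|\theta-\pi l|\geq|l|$. The bound follows from the decay of $\varphi$. For 3., write $\Phi_{N,J}(\lambda)=\sum_l\Phi(N2^{-J}(\theta-\pi l))$.
\end{proof}

Let $\Pi_q$ be the restriction to the half-open square $q$. For $q$ of level $j$, set
$$X_q(U,m)=\Tr\Pi_q\phi_j(H_{\one,m})-\Tr\Pi_q\phi_j(H_{U,m}).$$
For $m\geq0$ or $\Re m>0$, set also
$${\mc I}_{N,J}(U,m)=\exp\frac1{2\nu}\Big(\Tr\Phi_{N,J}(H_{\one,m})-\Tr\Phi_{N,J}(H_{U,m})\Big).$$
By the lemma,
\begin{equation}\label{eq:split}
|{\mc D}_N(U,m)|={\mc I}_{N,J}(U,m)\exp\Big(\frac1{2\nu}\sum_{j=J}^{n-1}\ \sum_{q\ {\rm of\ level}\ j}X_q(U,m)\Big).
\end{equation}

\subsection{Varying the connection in one square}

\begin{Lem}\label{Lem:square}
Let $q$ be of level $j$, $4\leq j<n$, and $\|m\|_\infty\leq\eps_0k$. Then $X_q(U,m)$ is a gauge invariant function of $U_{|B_q}$, and:
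\begin{enumerate}
\item $X_q(U,m)\leq C$ for every $U$;
\item if $\eps=[U]_q\leq\eps_0$, then $|X_q(U,0)|\leq C\eps^2$ and $|X_q(U,m)-X_q(U,0)|\leq C\eps^2\|m\|_\infty/k$.
\end{enumerate}
\end{Lem}
\begin{proof}
The trace $\Tr\Pi_q\phi_j(H_{U,m})$ is a sum over closed paths of at most $N/k$ steps which start in $q$. These stay in $B_q$. This gives the first assertion, and allows us to compute on the small torus whenever the field is small.

1. Since $\phi_j\geq0$, we have $X_q\leq\Tr\Pi_q\phi_j(H_{\one,m})$. On the small torus, this is at most $C\Tr(1+(L_0+M)^2)^{-3}$, which is bounded by Lemma \ref{Lem:form} and \eqref{eq:trace}.

2. Set $\Psi(L)=\Tr\Pi_q\phi_j(kL)$, and consider the family $L=L_0+tQ+t'M$, $t,t'\in[0,1]$. By convexity its spectra lie in $[-7N/k,7N/k]$.

{\bf Step 1: variations.} Let $\Gamma$ be the contour at distance $1$ from this interval. The derivative $d^l\Psi(L)(Q_1,\dots,Q_l)$ is the sum, over the orderings of the $Q_i$, of
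$$\frac1{2i\pi}\oint_\Gamma\phi_j(kz)\Tr\left(\Pi_qS_zQ_1S_z\cdots Q_lS_z\right)dz .$$
Let $l\leq3$, and let $s_1,\dots,s_l\leq\frac12$ satisfy $T=l+1-2\sum s_i>2$. Factor out $\omega^{-1/2}$ on both sides of each $S_z$, and $\omega^{s_i}$ on both sides of each $Q_i$. The product then consists of bounded operators and of nonpositive powers of $\omega$, with total exponent $-T$. H\"older's inequality for Schatten norms bounds the contribution of these powers by $\Tr\omega^{-T}$. With \eqref{eq:trace} and Lemmas \ref{Lem:form} and \ref{Lem:decomp}, we obtain
\begin{equation}\label{eq:var}
|d^l\Psi(L)(Q_1,\dots,Q_l)|\leq C\prod_i\|\omega^{-s_i}Q_i\omega^{-s_i}\| .
\end{equation}

{\bf Step 2: the first variation.} The formula for $H_{U,m}$ makes sense for arbitrary $U_\mu(x)\in{\rm End}(V)$, and is real affine in these matrices. Fix an orthonormal basis of $V$ to define complex conjugation. Then
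$$\sigma_1\overline{(D_U+m)}\sigma_1=D_{\bar U}+\bar m=\sigma_3(D_{\bar U}+m)^*\sigma_3 .$$
Since $\phi_j$ is even and real, $\Tr\Pi_q\phi_j(H_{U,m})$ is invariant under $U\mapsto\bar U$ (this is Furry's charge conjugation argument). Its differential at $U=\one$ depends only on the traces of the increments, because $H_{\one,m}$ acts trivially on $V$. By the invariance, it depends only on their real parts. Hence
$$d\Psi(L_0+t'M)(Q)=d\Psi(L_0+t'M)(Q'),$$
where $Q'$ is obtained from $Q$ by replacing each $U_e-1$ with the scalar $\Re\Tr_V(U_e-1)/\dim V$. By unitarity this scalar is $O(\eps^2(ka)^{2\alpha})$. So $\|Q'\|\leq C\eps^2(ka)^{3/4}$, and
$$\|\omega^{1/4}Q'\omega^{1/4}\|\leq C\eps^2 .$$

{\bf Step 3.} Taylor's formula now reads
$$-X_q(U,t'm)=d\Psi(L_0+t'M)(Q')+\int_0^1(1-t)\,d^2\Psi(L_0+tQ+t'M)(Q,Q)\,dt .$$
Apply \eqref{eq:var} with exponent $-\frac14$ for $Q'$ and $s$ for $Q$. The values of $T$ are $\frac52$ and $\frac{11}5$, so both terms are $O(\eps^2)$. Differentiating in $t'$ adds the argument $M$, with exponent $0$ and norm at most $\|m\|_\infty/k$. This gives the second estimate.
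\end{proof}

\subsection{Summing over squares}

Define
$$Y_q=X_q(U,0)1_{\{[U]_q\leq\eps_0\}},\qquad b_{N,J}=\frac1{2\nu}\sum_{j=J}^{n-1}\ \sum_{q\ {\rm of\ level}\ j}\E^qY_q,\qquad b_N=b_{N,4}.$$
These constants do not depend on the mass. By Lemmas \ref{Lem:indep} and \ref{Lem:square}, $|\E^qY_q|\leq Ck^{-2}$, so that $|b_N-b_{N,J}|\leq CJ$. Define $\eta_{N,J}(U,m)$ by letting $b_{N,J}+\eta_{N,J}$ be the argument of the exponential in \eqref{eq:split}. Thus
\begin{equation}\label{eq:split2}
e^{-b_N}|{\mc D}_N|={\mc I}_{N,J}\,e^{b_{N,J}-b_N}\,e^{\eta_{N,J}} .
\end{equation}

\begin{Lem}\label{Lem:sum}
Let $4\leq J<n$ and $\|m\|_\infty\leq\min(m_*,\eps_02^J)$. With constants depending also on $m_*$,
$$\E_N\exp(c2^J\eta_{N,J})\leq C,\qquad\P_N(|\eta_{N,J}|>t)\leq Ce^{-c2^Jt}\quad(0<t<1).$$
\end{Lem}
\begin{proof}
Set $Z_q=[U]_q^2/k+1_{\{[U]_q>\eps_0\}}$. Then $|Y_q|+Z_q\leq C[U]_q^2$ and $\E^qZ_q\leq Ck^{-3}$. Let $\xi_q$ be either $Y_q-\E^qY_q$ or $Z_q-\E^qZ_q$. By Lemma \ref{Lem:indep}, $k^2\xi_q$ is centred and has a bounded exponential moment under $\P^q$. So $\E^qe^{t\xi_q}\leq\exp(Ct^2k^{-4})$ for $|t|\leq ck^2$. Take $t=\pm ck$ and multiply over one class, which has at most $k^2$ elements. By Lemma \ref{Lem:indep} and H\"older's inequality over the classes,
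$$\E_N\exp\Big(ck\Big|\sum_{q\ {\rm of\ level}\ j}\xi_q\Big|\Big)\leq C .$$
Set
$${\mc E}=\sum_{j=J}^{n-1}\Big(\Big|\sum_{q\ {\rm of\ level}\ j}(Y_q-\E^qY_q)\Big|+\sum_{q\ {\rm of\ level}\ j}Z_q\Big).$$
Convexity of the exponential, with weights $2^{J-j-1}$, gives $\E_N\exp(c2^J{\mc E})\leq C$.

By Lemma \ref{Lem:square}, $X_q(U,m)\leq Y_q+CZ_q$ for every $U$. Hence $\eta_{N,J}\leq C{\mc E}$. If ${\mc E}<1$, then $[U]_q\leq\eps_0$ for all the squares involved, and the same lemma gives $|\eta_{N,J}|\leq C{\mc E}$. Both claims follow.
\end{proof}

\section{The continuum limit}

\subsection{Determinants}

For a continuous connection with $[U]<\infty$ and a mass $m\geq0$, set
$${\mc I}_J(U,m)=\exp\frac12\Big(\Tr\Phi(2^{-J-3}\sH_{\one,m})-\Tr\Phi(2^{-J-3}\sH_{U,m})\Big).$$
The function $e^{-\Phi(x)}$ is comparable to $|x|$ near zero and tends rapidly to $1$ at infinity. So ${\mc I}_J$ is the ratio of the determinants of $\sD_U+m$ and $\sD_\one+m$, with a smooth spectral cutoff at scale $2^J$. As on the lattice, $\ker(\pm\sD_U+m)\subset\ker\sD_U$, and these kernels are trivial if $m>0$. Hence ${\mc I}_J$ is finite, and it is positive if $m>0$ or $\ker\sD_U=0$.

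\begin{Thm}\label{Thm:det}
There are constants $\beta_J$ such that, for every mass $m\geq0$, the limit
$${\mc D}(U,m)=\lim_{J\rightarrow\infty}e^{-\beta_J}{\mc I}_J(U,m)$$
exists $\P$-almost surely and vanishes only if $\sH_{U,m}$ has a kernel. They are normalised by $\E{\mc D}(U,1)=1$. For either action and for $r=0,1$, set $c_N=1/\E_N{\mc D}_N(U,1)$. Then:
\begin{enumerate}
\item For masses $m_1,\dots,m_F\geq0$, the law of $(U,c_N{\mc D}_N(U,m_1),\dots,c_N{\mc D}_N(U,m_F))$ under $\P_N$ converges to that of $(U,{\mc D}(U,m_1),\dots,{\mc D}(U,m_F))$ under $\P$.
\item For $m\geq0$ and $p<\infty$, $\E_N|c_N{\mc D}_N(U,m)|^p$ is bounded as $N\rightarrow\infty$. The same holds uniformly over complex masses with $\Re m\geq\delta$ and $|m|\leq1/\delta$, for any $\delta>0$.
\end{enumerate}
\end{Thm}
\begin{proof}
{\bf Step 1: moments.} The scheme is that of Nelson's stability bound (\cite{Nel}). Given $p$, choose $J$ so large that Lemma \ref{Lem:sum} applies with $c2^J\geq p$. Since $\Phi_{N,J}\geq0$,
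$${\mc I}_{N,J}(U,m)\leq\exp\left(\Tr\Phi_{N,J}(H_{\one,m})/2\nu\right).$$
The spectrum of $H_{\one,m}$ stays away from zero. For $m\geq0$ this follows from Proposition \ref{Prop:spec}, and for $\Re m\geq\delta$ it follows from $D_\one+D_\one^*\geq0$. So the right-hand side is bounded, by \eqref{eq:weyl} and Lemma \ref{Lem:decomp}. By \eqref{eq:split2}, $e^{-b_N}{\mc D}_N(U,m)$ is bounded in $L^p$, with the stated uniformity.

{\bf Step 2: convergence along a subsequence.} Start from any subsequence. By Lemmas \ref{Lem:conv} and \ref{Lem:indep} and Skorokhod's representation, we may extract further and realise $U_N\sim\P_N$ and $U\sim\P$ on one space, so that \eqref{eq:seq} holds almost surely with a random $K$. We may also assume that $b_N-b_{N,J}$ has a limit $\beta_J$ for every $J$. By Proposition \ref{Prop:spec} and Lemma \ref{Lem:decomp}, almost surely
$${\mc I}_{N,J}(U_N,m)e^{b_{N,J}-b_N}\longrightarrow{\mc G}_J(m):=e^{-\beta_J}{\mc I}_J(U,m),$$
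the contribution of large eigenvalues being uniformly small by \eqref{eq:weyl}.

Compare \eqref{eq:split2} for $J$ and $J+1$, use Lemma \ref{Lem:sum}, and let $N\rightarrow\infty$. Outside an event of probability $C\exp(-c2^{J/2})$,
$$\exp(-2^{-J/2})\,{\mc G}_J\leq{\mc G}_{J+1}\leq\exp(2^{-J/2})\,{\mc G}_J .$$
By the Borel-Cantelli lemma, ${\mc G}_J(m)$ converges almost surely to a finite limit ${\mc G}(m)$, which vanishes only if the ${\mc G}_J(m)$ do. By \eqref{eq:split2} and Lemma \ref{Lem:sum} again, $e^{-b_N}{\mc D}_N(U_N,m)\rightarrow{\mc G}(m)$ in probability. By Step 1, this convergence holds in every $L^p$. In particular $e^{-b_N}/c_N\rightarrow\E{\mc G}(1)\in(0,\infty)$, and
$$c_N{\mc D}_N(U_N,m)\longrightarrow{\mc G}(m)/\E{\mc G}(1).$$

{\bf Step 3: uniqueness.} The variables ${\mc I}_J$ and the measure $\P$ do not depend on the subsequence, on the action, or on $r$. Only the constants $\beta_J$ may do so. If $(\beta_J)$ and $(\beta'_J)$ arise from two such choices, both $e^{-\beta_J}{\mc I}_J(U,1)$ and $e^{-\beta'_J}{\mc I}_J(U,1)$ have finite positive limits. So $\beta_J-\beta_J'$ converges, and ${\mc G}(m)/\E{\mc G}(1)$ is the same for both. Adding $\log\E{\mc G}(1)$ to $\beta_J$ gives the normalisation. This proves 1. By Step 2, $c_Ne^{b_N}$ is bounded, so 2. follows from Step 1.
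\end{proof}

Note that $|\log c_N|\leq C\log N$. Apart from the free determinant in \eqref{eq:weight}, this vacuum term is the only renormalisation. In particular the mass of Wilson fermions need not be tuned.

\subsection{Zero modes}

In order to normalise the measure when some masses vanish, we need the following.

\begin{Lem}\label{Lem:zero}
$\P(\ker\sD_U=0)>0$.
\end{Lem}
\begin{proof}
Let $\lambda(U)$ be the smallest eigenvalue of $|\sH_{U,0}|$. It is continuous on each compact set $\{[U]\leq K\}$. Indeed, if $U_i\rightarrow U$ in this set, apply Proposition \ref{Prop:spec} to $U_i^{(n_i)}$, where $n_i$ is so large that the lattice eigenvalue is within $1/i$ of $\lambda(U_i)$. Thus the property ``$\lambda=0$ almost surely'' passes to weak limits of laws under which $[U]$ is tight. Assume that it holds under $\P$.

Let $\P(\cdot|v)$ be the law of $U$ given $U^{(j)}=v$. It is weakly continuous in $v$, since heat kernels are continuous and positive. Set $t=g^24^{-j}$. A dyadic rectangle is either a union of squares of level $j$, or a row of at most $2^j$ congruent pieces, each filling at most half of such a square. Consider a piece of area $t'/g^2$ in a square $q$. Integrating out the rest of $q$ shows that its holonomy has, up to conjugation, a density at most
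\begin{equation}\label{eq:bridge}
\hk_{t'}(\cdot)\,\hk_{t/2}(1)/\hk_t(v_{\partial q}).
\end{equation}
For fixed $j$, the union bound of Lemma \ref{Lem:indep} then shows that $[U]$ is tight, uniformly in $v$. Hence $\lambda=0$ almost surely under $\P(\cdot|v)$ for every $v$, and in particular for $v=\one$.

For $v=\one$, tightness is also uniform in $j$. In that case the ratio in \eqref{eq:bridge} is bounded, and unions of squares have trivial holonomy. Choose a gauge in which $U$ is trivial along all the lines of $\Lambda_j$. The squares are then independent. For a row of pieces, let $\Gamma_b,\Gamma'_b$ be the holonomies along the two long sides through the first $b$ pieces. Then
$$U_{\partial R}-1=\sum_b\Gamma_{b-1}(u_b-1)(\Gamma'_{b-1})^{-1},$$
where $u_b$ is independent of the previous squares and has the symmetric density $\hk_{t'}\hk_{t-t'}/\hk_t(1)\leq C\hk_{t'}$. The martingale argument of Lemma \ref{Lem:conv} gives $|U_{\partial R}-1|$ a Gaussian tail on the scale $|R|^{1/2}$, uniformly in $j$. Tightness follows as before.

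As $j\rightarrow\infty$, these laws converge to the point mass at $\one$. So $\lambda(\one)=0$, which is false.
\end{proof}

\subsection{Correlators}

An {\em observable} ${\mc O}$ is a continuous function of some $U^{(j)}$, for instance a product of Wilson loops $\Tr U_\gamma$ along dyadic paths. For $\underline m=(m_1,\dots,m_F)$, set
$${\mc Z}_N({\mc O};\underline m)=c_N^F\,\E_N\Big({\mc O}\prod_{i=1}^F{\mc D}_N(U,m_i)\Big),\qquad{\mc Z}({\mc O};\underline m)=\E\Big({\mc O}\prod_{i=1}^F{\mc D}(U,m_i)\Big).$$
The expectation of ${\mc O}$ in lattice QCD with $F$ flavours is ${\mc Z}_N({\mc O};\underline m)/{\mc Z}_N(1;\underline m)$. A derivative in $m_i$, in the direction of a function $f$, inserts the scalar density $\int f\bar\psi_i\psi_i$; the denominator in \eqref{eq:weight} subtracts its free cumulants. For rooted fermions this is the definition of the density.

\begin{Thm}\label{Thm:QCD}
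Let $m_1,\dots,m_F\geq0$. For the Wilson or Villain action, and for Wilson or rooted staggered fermions, we have for every observable
$$\frac{{\mc Z}_N({\mc O};\underline m)}{{\mc Z}_N(1;\underline m)}\longrightarrow\frac{{\mc Z}({\mc O};\underline m)}{{\mc Z}(1;\underline m)} .$$
The limit is the same in all four cases. It is the expectation under a probability measure whose density with respect to $\P$ is in $L^p$ for all $p<\infty$.

If all the $m_i$ are positive, then every derivative of ${\mc Z}_N({\mc O};\underline m)$ with respect to the masses, in the directions of continuous functions, converges to the corresponding derivative of ${\mc Z}({\mc O};\underline m)$.
\end{Thm}
\begin{proof}
By Theorem \ref{Thm:det} and H\"older's inequality, the integrands converge in law and are bounded in every $L^p$. So ${\mc Z}_N({\mc O};\underline m)\rightarrow{\mc Z}({\mc O};\underline m)$, and the limiting weight is in every $L^p$. This weight is positive on $\{\ker\sD_U=0\}$, so that ${\mc Z}(1;\underline m)>0$ by Lemma \ref{Lem:zero}.

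For positive masses, replace $m_i$ with $m_i+\sum_lz_{il}f_{il}$, where the $f_{il}$ are finitely many real continuous functions. On a fixed polydisc around $z=0$, ${\mc Z}_N$ is holomorphic in $z$, and it is uniformly bounded by Theorem \ref{Thm:det}. It converges for real $z$. By Vitali's theorem it converges together with all its derivatives.
\end{proof}

\end{document}
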